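\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Kfield}{\mathbb{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\RS}{\operatorname{RS}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\eps}{\varepsilon}

\title{\textbf{NP-Hardness of Reed--Solomon Decoding\\[0.18em]
at Gap $n/\log n$ and at Full Length}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Wan and Zhang recently showed that decoding an $[n,K]$ Reed--Solomon code at radius $n-K-d$ is NP-complete for $d=\lfloor n^\alpha\rfloor$, $\alpha<1/2$, over alphabets of superpolynomial size. We prove NP-completeness under deterministic reductions for every $\alpha<1$, at every constant rate, in every fixed characteristic, and over alphabets of size at most $n^6$. Under randomized reductions the gap $d$ can be any constant multiple of $n/\log n$. We also obtain a gap of order $n/\log n$ over polynomial-size fields of characteristic greater than~$n$. There this order is optimal unless NP has randomized subexponential-time algorithms.

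The same construction shows that decoding the standard full-length Reed--Solomon codes is NP-hard under randomized reductions, at a rate tending to zero. A separate randomized reduction reaches every $\alpha<1$ over large prime fields. The main ingredient is the interaction of two Frobenius symmetries: the values of a polynomial whose roots lie on two subfield lines obey relations indexed by the hexagonal lattice.
\end{abstract}

\section{Introduction}

Let $\D$ be a set of $n$ elements of a finite field $\F_Q$. The Reed--Solomon code~\cite{RS} of dimension $K$ on $\D$ is
\begin{equation}
\RS_K(\D)=\bigl\{(f(x))_{x\in\D}: f\in\F_Q[X],\ \deg f<K\bigr\}.
\end{equation}
It has \emph{full length} if $\D=\F_Q^\times$ (the primitive code) or $\D=\F_Q$ (the extended code). By interpolation, every word agrees with some codeword in $K$ positions. \emph{Bounded-distance decoding with gap $d$} asks, given $\D$ and a word $y:\D\to\F_Q$, whether some codeword agrees with $y$ in at least $K+d$ positions. The decoding radius is then $d$ less than the covering radius $n-K$. The question we study is how large $d$ can be, and how simple the code can be, before this problem ceases to be NP-hard.

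The Guruswami--Sudan algorithm solves the problem when $K+d>\sqrt{nK}$~\cite{GS}. In large characteristic, the recent algorithm of Brakensiek, Chen, Putterman, Zhang, and Zheng~\cite{BCPZZ} handles every gap $d=\Omega(n)$ at constant rate in time polynomial in~$Q$; see also~\cite{Jer,HKS,DKT}.

In the other direction, Guruswami and Vardy~\cite{GV} proved NP-hardness for $d=1$ over exponentially large fields. They asked about smaller fields and about full-length codes. Gandikota, Ghazi, and Grigorescu~\cite{GGG} reached $d=\Theta(\log n/\log\log n)$, again over exponentially large fields. Wan and Zhang~\cite{WZ} reached $d=\lfloor n^\alpha\rfloor$ for each $\alpha<1/2$, at rate tending to $1/2$, over extension fields of size $2^{\Theta(n^\eta\log n)}$ with $0<\eta<1$. Among the problems they leave open are the exponents $1/2\le\alpha<1$, linear gaps, polynomial-size alphabets, full-length codes, and prime fields. For full-length codes, the evidence of hardness known to us is the reduction from discrete logarithms of Cheng and Wan~\cite{CW07,CW10}.

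In what follows, logarithms are natural, and bounds on a function of $n$ are required only for large~$n$. Unless stated otherwise, a \emph{randomized reduction} is a polynomial-time many-one reduction that always maps no-instances to no-instances and maps yes-instances to yes-instances with probability $1-o(1)$. A problem that is NP-hard in this sense is not in P unless $\mathrm{NP}=\mathrm{RP}$.

\begin{theorem}[Main theorem]\label{thm:main}
Fix a prime $p$ and rationals $R,\eps\in(0,1)$. Let $d=d(n)\ge n^\eps$ be an integer-valued function computable in time $\poly(n)$. Consider bounded-distance decoding with gap $d$ for Reed--Solomon codes of length $n$ and dimension $K=\lfloor Rn\rfloor$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $d\le n^{1-\eps}$, the problem is NP-complete under deterministic polynomial-time many-one reductions over fields of characteristic $p$ and size at most $n^6$.
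\item If $d=O(n/\log n)$, it is NP-hard under randomized reductions over fields of characteristic $p$ and size at most $n^{12}$.
\item If $d\le\frac{\min(R,1-R)}{500}\cdot\frac{n}{\log n}$, it is NP-hard under randomized reductions over fields of characteristic greater than $n$ and size at most $n^{12}$.
\end{enumerate}
\end{theorem}

Part (a) covers $d=\lfloor n^\alpha\rfloor$ for every rational $0<\alpha<1$. Part (c) has the best possible order of magnitude, as one sees by tracking the parameters in the algorithm of~\cite{BCPZZ}.

\begin{proposition}[Sharpness]\label{prop:sharp}
Fix $R\in(0,1)$, let $K=\lfloor Rn\rfloor$, and suppose that $d\log n/n\to\infty$. Over fields of characteristic greater than $n$ and size $\poly(n)$, bounded-distance decoding with gap $d$ is solvable in deterministic time $2^{n^{o(1)}}$. It is therefore not NP-hard, even under randomized reductions, unless SAT on inputs of length $N$ has a randomized algorithm running in time $2^{N^{o(1)}}$.
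\end{proposition}

Since our alphabets have polynomial size, we can afford to extend the received word to the whole field. This answers the full-length question under randomized reductions.

\begin{theorem}[Full-length codes]\label{thm:full}
Fix a prime $p$ and a rational $0<\kappa<1/24$. For $Q$ a power of $p$, put $K=\lfloor Q^\kappa\rfloor$. It is NP-hard under randomized reductions to decide whether a given word agrees with a codeword of $\RS_K(\F_Q)$ in at least $4K$ positions. The same holds for $\RS_K(\F_Q^\times)$. In particular, maximum-likelihood decoding of both families is NP-hard under randomized reductions.
\end{theorem}

These results use subfields. Over prime fields, a different argument gives all exponents below~$1$, at the price of a large alphabet.

\begin{theorem}[Prime fields]\label{thm:prime}
Fix a rational $0<\alpha<1$. Bounded-distance decoding with $n$ even, $d=\lfloor n^\alpha\rfloor$, and $K=n/2-d$ is NP-hard over prime fields of size $2^{O(n)}$, under randomized reductions with two-sided error $o(1)$.
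\end{theorem}

The codes in Theorem~\ref{thm:full} have rate tending to zero. We do not prove hardness at full length and constant rate simultaneously, or over prime fields of polynomial size.

Our main reduction builds a word for which a nearby codeword yields a polynomial $F$ with all its roots in $\F_q\cup\theta\F_q$, where $\theta\in\F_{q^3}$. Such a polynomial factors as $F_1(X)F_2(X/\theta)$ with $F_1,F_2$ over $\F_q$. Each factor respects a Frobenius symmetry of order three, and the orbits of the two symmetries interlock like the two vertex classes of the hexagonal lattice. Values of $F_1$ and $F_2$ become variables at the vertices, and values of $F$ become constraints on the edges. A pair of evaluation points conjugate over $\F_{q^3}$ lets an edge choose between two values, which is enough to express planar $3$-coloring.

From Wan and Zhang~\cite{WZ} we take the idea of a pool of points on subfield lines, in which the Weil bound guarantees a completion that the reduction never has to find. The use of products of distinct linear factors in a prescribed residue class goes back to Cheng and Wan~\cite{CW07}. The substitution $X\mapsto X^M$, which we use to enlarge the gap, is familiar from list-size lower bounds; see~\cite{AGG} and its references.

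\paragraph{Organization.}
Section~\ref{sec:prelim} states the Weil bound and sets up the source problem. Section~\ref{sec:history} explains the two obstacles in the earlier reduction. Sections~\ref{sec:completion} and~\ref{sec:frobenius} develop the arithmetic and algebraic tools, and Section~\ref{sec:reduction} gives the reduction. Sections~\ref{sec:main}--\ref{sec:sharp} prove the four results above. Section~\ref{sec:open} compares them with earlier work and lists open problems.

\section{Algebraic and combinatorial preliminaries}\label{sec:prelim}

\subsection{The Weil bound for linear factors}

Let $\F$ be a finite field, $0\ne h\in\F[X]$, and $j\ge0$. Call two monic polynomials coprime to $h$ equivalent if they are congruent modulo $h$ and have the same $j$ coefficients after the leading one, missing coefficients being read as zero. Under multiplication the classes form an abelian group $\mathcal H(h,j)$ of order $|\F|^j\,|(\F[X]/h)^\times|$, introduced by Hayes~\cite{Hayes}. In particular, $\mathcal H(h,0)=(\F[X]/h)^\times$. We use the following standard consequence of the Riemann hypothesis for curves; see~\cite{Hsu,Gao}.

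\begin{theorem}[Weil bound]\label{thm:weil}
Every nontrivial character $\chi$ of $\mathcal H(h,j)$ satisfies
\[
\Bigl|\sum_{x\in\F,\ h(x)\ne0}\chi(X-x)\Bigr|\le(\deg h+j-1)\sqrt{|\F|}.
\]
\end{theorem}

\subsection{Realizing a hexagonal graph on the line}

A \emph{realization} of a graph with edge lengths $w_e$ is an integer-valued function $c$ on its vertices such that $|c(z)-c(z')|=w_e$ for each edge $e=(z,z')$. Saxe~\cite{Saxe} proved that the existence of a realization is NP-complete. We need a lattice version of this fact. Let $\omega=e^{2\pi i/3}$.

\begin{definition}
A \emph{hexagonal instance of size $N$}, with $N$ given in unary, is a bipartite graph $\Gamma=(V,E)$ with lengths $w_e\in\{0,1,3\}$ and the following properties. The vertices are at most $2N^2$ nonzero elements $z\in\Z[\omega]$, each with $|z|\le4N$ and $|\arg z|<\pi/3$. Each edge joins a left vertex $z$ to a right vertex $z-\omega^i$ for some $i\in\{0,1,2\}$. The number $m=|E|$ satisfies $1\le m\le3N^2$.
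\end{definition}

An instance of size $N$ is also an instance of every larger size, so we may always assume that $N$ exceeds any given constant.

\begin{lemma}\label{lem:source}
It is NP-hard under deterministic many-one reductions to decide whether a hexagonal instance has a realization.
\end{lemma}

\begin{proof}
Three-colorability is NP-complete for planar graphs of maximum degree four~\cite{GJS}. Such a graph can be drawn in polynomial time in a grid $\{1,\dots,N\}^2$ of polynomial size, with its edges represented by internally disjoint grid paths~\cite{TT}. After doubling the scale, each path has at least two unit edges. Give one of them length $1$, another length $3$, and the rest length $0$. The possible differences between the ends of a path are then exactly $\pm2$ and $\pm4$. So a proper coloring with colors $0,2,4$ extends to a realization, and any realization reduces modulo $3$ to a proper coloring.

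Now replace each grid point $v=(x,y)$ by the left vertex
\[
z_v=x(1-\omega)+y(1-\omega^2)
\]
and the right vertex $z_v-1$, joined by an edge of length $0$. Left and right vertices are distinct, since they differ modulo $1-\omega$. Replace a grid edge from $v$ to $v'=(x+1,y)$ or $v'=(x,y+1)$ by an edge of the same length from $z_v$ to $z_{v'}-1$. The latter point is $z_v-\omega$ or $z_v-\omega^2$, respectively. Contracting the new edges of length $0$ recovers the grid graph, so realizability is unchanged. Finally, $z_v$ and $z_v-1$ have real part between $x+y$ and $\frac32(x+y)$, and imaginary part $\frac{\sqrt3}2(y-x)$. This gives the bounds on modulus and argument.
\end{proof}

\section{Earlier hardness and the square-root bottleneck}\label{sec:history}

The reductions of~\cite{GGG,WZ} ask for a subset of the field with $d$ prescribed power sums, and they recover a satisfying assignment from the first of these. The whole formula is therefore checked by a single equation in the field, which forces a superpolynomial alphabet. The other $d-1$ power sums must be repaired. In~\cite{WZ} the repair uses the Weil bound on entire lines over $\F_q$. This needs $q>d^2$, and hence $n>d^2$.

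We check each edge of $\Gamma$ at its own evaluation points, so an extension of constant degree suffices. Moreover, our soundness proof uses the gap only to force the decoded polynomial into a subfield, and it holds for every pool contained in the two lines. We are thus free to choose convenient witnesses and pools. Taking the witness to be essentially a polynomial in $X^M$ multiplies the gap by $M$. Thinning the pool at random leaves only $O(\log n)$ points per prescribed coefficient.

\section{Completion by products of linear factors}\label{sec:completion}

Let $\ell\ge4$ be a prime power. Let $h=X^\delta h_0\in\F_\ell[X]$, where $\delta\ge1$ and $h_0$ has no root in $\F_\ell$. Put
\[
U_h=\{g\in(\F_\ell[X]/h)^\times:g(0)=1\},
\qquad
G_S(X)=\prod_{x\in S}(1-X/x)\quad(S\subseteq\F_\ell^\times).
\]
Then $|U_h|\le\ell^{\deg h-1}$, and each $G_S$ represents an element of $U_h$. Call $A\subseteq\F_\ell^\times$ \emph{unbiased for $h$} if
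\[
\Bigl|\sum_{x\in A}\chi(1-X/x)\Bigr|\le\frac{|A|}2
\]
for every nontrivial character $\chi$ of $U_h$. The second part of the next lemma is the abelian case of the sampling argument of Alon and Roichman~\cite{AR}.

\begin{lemma}[Unbiased sets]\label{lem:unbiased}
Suppose $\deg h\le\sqrt\ell/8$. Then $A_0=\F_\ell\setminus\{0,1\}$ is unbiased for $h$. A uniformly random $a$-element subset of $A_0$ is unbiased for $h$ with probability at least $1-4\ell^{\deg h}e^{-a/64}$.
\end{lemma}

\begin{proof}
Extend a nontrivial character $\chi$ of $U_h$ to $(\F_\ell[X]/h)^\times=\F_\ell^\times\times U_h$, trivially on the constants. Then $\chi(1-X/x)=\chi(X-x)$. By Theorem~\ref{thm:weil}, the sum over $A_0$ has modulus at most
\[
(\deg h-1)\sqrt\ell+1\le\ell/8\le|A_0|/4.
\]
Now consider the sum over a random $a$-subset. By Hoeffding's inequality for sampling without replacement~\cite{Hoe}, its real part deviates from its mean by more than $a/(4\sqrt2)$ with probability at most $2e^{-a/64}$, and likewise for its imaginary part. If neither event occurs, the sum has modulus at most $a/4+a/4$. Take a union bound over $\chi$.
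\end{proof}

\begin{theorem}[Completion]\label{thm:completion}
Let $A$ be unbiased for $h$, and let $t$ be an integer with
\begin{equation}\label{eq:room}
\min(t,|A|-t)\ge8\deg h\cdot\log\ell.
\end{equation}
Then for each $g\in U_h$, at least $\binom{|A|}t\ell^{-\deg h}$ of the $t$-element subsets $S\subseteq A$ satisfy $G_S\equiv g\pmod h$.
\end{theorem}

\begin{proof}
Put $\lambda=t/|A|$, and include each element of $A$ in $S$ independently with probability $\lambda$. For $|w|=1$,
\[
|1-\lambda+\lambda w|^2=1-2\lambda(1-\lambda)(1-\operatorname{Re}w)
\le\exp\bigl(-2\lambda(1-\lambda)(1-\operatorname{Re}w)\bigr).
\]
Since $A$ is unbiased, it follows for nontrivial $\chi$ and $|\zeta|=1$ that
\[
\bigl|\E\,\zeta^{|S|}\chi(G_S)\bigr|
=\prod_{x\in A}\bigl|1-\lambda+\lambda\zeta\chi(1-X/x)\bigr|
\le e^{-\lambda(1-\lambda)|A|/2}\le\ell^{-2\deg h}.
\]
The last step uses $\lambda(1-\lambda)|A|\ge\frac12\min(t,|A|-t)$. The coefficient of $\zeta^t$ in the expectation obeys the same bound. Also $\Pr(|S|=t)\ge1/(|A|+1)\ge1/\ell$, because $t$ is the most likely size. Hence, for a uniformly random $t$-subset,
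\[
|\E\,\chi(G_S)|\le\ell^{1-2\deg h}\le\frac1{2|U_h|}.
\]
Fourier inversion on $U_h$ gives $\Pr(G_S\equiv g)\ge1/(2|U_h|)\ge\ell^{-\deg h}$.
\end{proof}

\section{The hexagonal lattice inside an extension field}\label{sec:frobenius}

Let $\Gamma$ be a hexagonal instance of size $N\ge2$. Let $\ell\ge10N^2$ be a prime power, and let $s\equiv1\pmod6$ be a positive integer. Set
\begin{equation}
q=\ell^s,\qquad M=\frac{q-1}{\ell-1},\qquad \Kfield=\F_{q^6}.
\end{equation}
The norm $x\mapsto x^M$ maps $\F_q^\times$ onto $\F_\ell^\times$, with fibers of size $M$. In the subfield $\F_{\ell^6}\subseteq\Kfield$ choose
\[
\gamma\in\F_\ell\text{ of order }\ell-1,\qquad
\beta\in\F_{\ell^2}\text{ of order }\ell+1,\qquad
\theta\in\F_{\ell^3}\text{ of order }\ell^2+\ell+1.
\]
Since $6\mid s-1$, we have $x^q=x^\ell$ on $\F_{\ell^6}$. In particular, $\theta\in\F_{q^3}\setminus\F_q$. For the same reason $M-1=\ell+\dots+\ell^{s-1}$ is divisible by both $\ell+1$ and $\ell^2+\ell+1$, so
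\begin{equation}\label{eq:fixed}
\beta^M=\beta,\qquad\theta^M=\theta.
\end{equation}

The assignment $\omega\mapsto\ell^2$ defines a ring homomorphism $\Z[\omega]\to\Z/(\ell^2+\ell+1)$, through which we define $\theta^z$ for $z\in\Z[\omega]$. Put $b(z)=\beta\theta^z$. The automorphisms $\sigma(x)=x^{q^2}$ and $\bar x=x^{q^3}$ of $\Kfield$ act by
\begin{equation}\label{eq:galois}
\sigma(b(z))=b(\omega z),\qquad \overline{b(z)}=\beta^{-1}\theta^z.
\end{equation}

\begin{lemma}[Distinct conjugates]\label{lem:distinct}
The $6|V|$ elements $\beta^{\pm1}\theta^{\omega^iz}$, for $z\in V$ and $i\in\{0,1,2\}$, are distinct and lie outside $\F_{q^3}$. The minimal polynomials $h_z\in\F_\ell[X]$ of the elements $b(z)$, $z\in V$, are distinct and have degree six.
\end{lemma}

\begin{proof}
The orders of $\beta$ and $\theta$ are coprime and $\beta^2\ne1$, so elements with opposite signs differ. In particular, none is fixed by $x\mapsto\bar x$. Suppose that $\theta^u=1$, where $u=\omega^iz-\omega^{i'}z'$. Then $\ell^2+\ell+1$ divides the integer $|u|^2$, which is a multiple of $u$ in $\Z[\omega]$. Since $|u|\le8N\le\ell$, we get $u=0$. The bound on the arguments of $z$ and $z'$ then gives $i=i'$ and $z=z'$. Finally, $\sigma$ and $x\mapsto\bar x$ generate the Galois group of $\F_{\ell^6}/\F_\ell$. By~\eqref{eq:galois}, the six elements belonging to $z$ are the roots of $h_z$.
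\end{proof}

To an edge $e=(z,z')$, with $z$ on the left and $z'=z-\omega^i$, attach the point $b_e=b(\omega^{-i}z)$. By Lemma~\ref{lem:distinct}, the $2m$ points $b_e,\bar b_e$ are distinct. By~\eqref{eq:galois},
\begin{equation}\label{eq:edge}
\sigma^i(b_e)=b(z),\qquad \sigma^i(b_e/\theta)=b(z').
\end{equation}
Thus $b_e$ is conjugate to the left end of the edge, and $b_e/\theta$ is conjugate to the right end.

\section{The hardness reduction}\label{sec:reduction}

\subsection{Construction of the received word}\label{subsec:construction}

We keep the notation of Section~\ref{sec:frobenius}. The construction also takes a set $A\subseteq\F_\ell\setminus\{0,1\}$, a dimension $K\ge1$, and a gap $d\ge2m$.

\paragraph{Step 1: the evaluation set.}
Let $\D=P\sqcup B$, where
\begin{align*}
P&=\bigl\{x\in\F_q:x^M\in A\cup\{1\}\bigr\}\ \sqcup\ \bigl\{\theta x:x\in\F_q,\ x^M\in A\bigr\},\\
B&=\{b_e:e\in E\}\ \sqcup\ \{\bar b_e:e\in E,\ w_e\ne0\}.
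\end{align*}
The pool $P$ lies in $\F_{q^3}^\times$, and
\begin{equation}\label{eq:length}
|\D|=(2|A|+1)M+|B|,\qquad |B|\le2m\le6N^2.
\end{equation}

\paragraph{Step 2: the degrees.}
Put $T=K+d-m$ and $D=d-m+1$, so that $T=D+K-1$. Write
\[
T=t_0+(t_1+t_2)M,\qquad 0\le t_0<M,\qquad 0\le t_1-t_2\le1.
\]
Choose any $t_0$ distinct $M$th roots of unity in $\F_q$. Let $W\in\F_q[X]$ be the polynomial of degree $t_0$ with these roots and with $W(0)=1$. This factor serves only to absorb the remainder $t_0$.

\paragraph{Step 3: the word.}
Define $\varphi:\D\to\Kfield$ by
\[
\varphi|_P=0,\qquad
\varphi(b_e)=W(b_e)\gamma^{w_e},\qquad
\varphi(\bar b_e)=W(\bar b_e)\gamma^{-w_e}\quad(w_e\ne0),
\]
and let $y(x)=(\varphi(x)-W(x))/x^D$.

To a polynomial $f\in\Kfield[X]$ of degree less than $K$ we associate
\begin{equation}\label{eq:F}
F=W+X^Df.
\end{equation}
Then $\deg F\le T$ and $F(0)=1$, and $f(x)=y(x)$ if and only if $F(x)=\varphi(x)$. If $f$ has coefficients in $\F_{q^3}$, then $F(\bar b_e)=\overline{F(b_e)}$. For such $f$,
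\begin{equation}\label{eq:choice}
\begin{aligned}
f(b_e)=y(b_e)&\iff F(b_e)=W(b_e)\gamma^{w_e},\\
f(\bar b_e)=y(\bar b_e)&\iff F(b_e)=W(b_e)\gamma^{-w_e}\qquad(w_e\ne0).
\end{aligned}
\end{equation}

\subsection{Correctness}

\begin{proposition}[Soundness]\label{prop:sound}
If a polynomial $f\in\Kfield[X]$ of degree less than $K$ agrees with $y$ in at least $K+d$ points of $\D$, then $\Gamma$ has a realization.
\end{proposition}

\begin{proof}
At least $K+d-2m\ge K$ agreements lie in $P$, where both the points and the received values belong to $\F_{q^3}$. By interpolation, $f\in\F_{q^3}[X]$. We have $W(b_e)\ne0$, and $\gamma^{2w_e}\ne1$ when $w_e\ne0$. So by~\eqref{eq:choice}, each edge contributes at most one agreement. The agreements in $P$ are roots of $F$, so there are at most $T$ of them.

Since $T+m=K+d$, both bounds are attained. Hence $F$ is a product of $T$ factors $1-X/x$ with $x\in P$, and for every edge there is a sign $\eps_e$ with $F(b_e)=W(b_e)\gamma^{\eps_ew_e}$. Grouping the factors according to the line containing $x$ gives
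\[
F(X)/W(X)=F_1(X)\,F_2(X/\theta),
\]
where $F_1,F_2\in\F_q(X)$ have all their finite zeros and poles in $\F_q$. For an edge $e=(z,z')$ with $z'=z-\omega^i$, evaluate at $b_e$ and apply $\sigma^i$. This automorphism fixes $\gamma$ and the coefficients of $F_1$ and $F_2$. By~\eqref{eq:edge},
\begin{equation}\label{eq:potential}
F_1(b(z))\,F_2(b(z'))=\gamma^{\eps_ew_e}.
\end{equation}

Take the alternating product of~\eqref{eq:potential} around a cycle of the bipartite graph $\Gamma$. The left sides cancel, so the alternating sum of the integers $\eps_ew_e$ is divisible by $\ell-1$. Its absolute value is at most $3m<\ell-1$, so it is zero. As this holds for every cycle, there is a function $c:V\to\Z$ with $c(z)-c(z')=\eps_ew_e$ on every edge. This is a realization.
\end{proof}

\begin{proposition}[Completeness]\label{prop:complete}
Let $\delta$ be an integer with $\delta M\ge d$, and put
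\begin{equation}\label{eq:modulus}
h=X^\delta\prod_{z\in V}h_z,\qquad\text{so that}\qquad \deg h\le\delta+12N^2.
\end{equation}
Suppose that $A$ is unbiased for $h$ and that both $t_1$ and $t_2$ satisfy~\eqref{eq:room}. If $\Gamma$ has a realization, then at least
\begin{equation}\label{eq:count}
\binom{|A|}{t_1}\binom{|A|}{t_2}\ell^{-2\deg h}>0
\end{equation}
polynomials of degree less than $K$ agree with $y$ in $K+d$ points.
\end{proposition}

\begin{proof}
Let $c$ be a realization. By the Chinese remainder theorem and Theorem~\ref{thm:completion}, the quantity~\eqref{eq:count} is a lower bound for the number of pairs $S_1,S_2\subseteq A$ with $|S_j|=t_j$ and
\[
G_{S_1}\equiv G_{S_2}\equiv1\pmod{X^\delta},\qquad
G_{S_1}\equiv\gamma^{c(z)},\quad G_{S_2}\equiv\gamma^{-c(z)}\pmod{h_z}\quad(z\in V).
\]
For such a pair, put
\[
F(X)=W(X)\,G_{S_1}(X^M)\,G_{S_2}\bigl((X/\theta)^M\bigr)\in\F_{q^3}[X].
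\]
This polynomial has degree $T$ and has $T$ distinct roots in $P$, which determine the pair. Since $\delta M\ge d\ge D$, it has the form~\eqref{eq:F} with $f\in\F_{q^3}[X]$ and $\deg f\le T-D=K-1$.

Let $e=(z,z')$ be an edge. By~\eqref{eq:fixed}, raising to the $M$th power fixes $b_e$ and $b_e/\theta$. By~\eqref{eq:edge}, these points are roots of $h_z$ and $h_{z'}$, respectively. Therefore
\[
F(b_e)=W(b_e)\gamma^{c(z)-c(z')}=W(b_e)\gamma^{\pm w_e}.
\]
By~\eqref{eq:choice}, each edge contributes an agreement, for a total of $T+m=K+d$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The problem is in NP, with $f$ as certificate. For hardness we reduce from Lemma~\ref{lem:source}. All estimates refer to $N\to\infty$, and we assume that $N$ exceeds a suitable constant. Put $\rho=\min(R,1-R)$.

In (a) and (b), let $\ell$ be the least power of $p$ that is at least $N^{5/\eps}$. In (c), let $\ell$ be the least prime that is at least $N^{5/\eps}$. In each case $N^2\le\ell^{2/5}$. The exponent $s$ will be constant. Hence $|\Kfield|=\poly(N)$, and the field and all the elements used in the construction can be found by exhaustive search in deterministic polynomial time.

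The set $A$ will have at least $\lfloor\sqrt\ell\rfloor$ elements. Given $s$ and $A$, apply Section~\ref{subsec:construction} with $n=|\D|$, $K=\lfloor Rn\rfloor$, and $d=d(n)$. By~\eqref{eq:length},
\[
n=(2+o(1))|A|M,\qquad n\ge\ell^{s-1/2}\ge\ell^{s/2}.
\]
Thus $|\Kfield|\le n^{12}$ and $d\ge\ell^{\eps/2}\ge N^{5/2}\ge2m$. By Proposition~\ref{prop:sound}, the reduction is sound for every choice of $A$. Since $d=o(n)$, we have $T=(R+o(1))n$, and therefore
\[
\min(t_j,|A|-t_j)=(\rho+o(1))|A|\qquad(j=1,2).
\]
By Proposition~\ref{prop:complete}, it remains to choose $s$, $A$, and $\delta$ so that
\begin{equation}\label{eq:goal}
\delta M\ge d,\qquad A\text{ is unbiased for }h,\qquad \deg h\cdot\log\ell\le\rho|A|/10.
\end{equation}

\emph{Part (a).} Fix $s\equiv1\pmod6$ with $s\eps\ge2$, and take $A=\F_\ell\setminus\{0,1\}$ and $\delta=1$. Then $q\le n\le3q$. Hence $|\Kfield|\le n^6$ and
\[
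d\le(3\ell^s)^{1-\eps}\le3\ell^{s-2}\le M.
\]
Since $\deg h=O(\ell^{2/5})$, the last condition in~\eqref{eq:goal} holds, and $A$ is unbiased by Lemma~\ref{lem:unbiased}. No randomness has been used.

\emph{Parts (b) and (c).} Fix $s\equiv1\pmod6$ such that
\[
d\le\frac{\rho s}{500}\cdot\frac n{\log n}
\]
for large $n$. In (c) we take $s=1$. Let $A$ be a random subset of $\F_\ell\setminus\{0,1\}$ of size $a=\lfloor\sqrt\ell\rfloor$, and put
\[
\delta=\Bigl\lfloor\frac{\rho a}{100\log\ell}\Bigr\rfloor.
\]
Then $\deg h\cdot\log\ell=(1+o(1))\rho a/100$, which gives the last condition in~\eqref{eq:goal}. By Lemma~\ref{lem:unbiased}, $A$ is unbiased with probability $1-e^{-\Omega(a)}$. Finally, $\log n=(s-\frac12+o(1))\log\ell$, so
\[
\delta M=(1+o(1))\,\frac{\rho(s-\frac12)}{200}\cdot\frac n{\log n}\ge d.
\]
In (c) we have $n=O(\sqrt\ell)$, so the characteristic $\ell$ exceeds $n$.
\end{proof}

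\section{Full-length codes}\label{sec:full}

Arbitrary values at the unused field elements could create unwanted nearby codewords. We fill these positions with the values of a rational function, so that every codeword gains at most a fixed number $L$ of agreements. The next lemma shows that, for a random rational function, one of the many witnesses in Proposition~\ref{prop:complete} gains exactly $L$.

\begin{lemma}[Random padding]\label{lem:padding}
Let $Q\to\infty$, and suppose $2\le K\le Q^{1/24}$ and $5K/2\le L\le3K$. Let $Z\subseteq\F_Q$ omit at most $\sqrt Q$ elements. Let $\mathcal F\subseteq\F_Q[X]$ be a set of polynomials of degree less than $K$ with $|\mathcal F|/L!\to\infty$. Choose independently a uniformly random monic polynomial $u$ of degree $L$ and a uniformly random polynomial $v$ of degree at most $L-K$. With probability $1-o(1)$, there is an $f\in\mathcal F$ such that $u-vf$ has $L$ distinct roots in $Z$.
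\end{lemma}

\begin{proof}
Let $\mathcal S$ be the set of monic polynomials of degree $L$ with $L$ distinct roots in $Z$, and let $\mathcal E_f$ be the event $u-vf\in\mathcal S$. The polynomial $u-vf$ is uniform among the monic polynomials of degree $L$. So, for every $f$,
\[
\Pr(\mathcal E_f)=\binom{|Z|}LQ^{-L}=\frac{1-o(1)}{L!}.
\]
The expected number of these events that occur tends to infinity. By Chebyshev's inequality, it suffices to show that, uniformly for $f\ne f'$,
\begin{equation}\label{eq:pair}
\Pr(\mathcal E_f\cap\mathcal E_{f'})\le\frac{1+o(1)}{L!^2}.
\end{equation}

Put $\Delta=f-f'$ and $j=K-1-\deg\Delta$. There are $Q^{2L-K+1}$ pairs $(u,v)$, and each is determined by $g=u-vf$ and $g'=u-vf'$. Since $g'-g=v\Delta$, it suffices to count the pairs $g,g'\in\mathcal S$ with
\[
\Delta\mid g'-g,\qquad \deg(g'-g)\le L-1-j.
\]
Let $Y$ be the set of roots of $\Delta$ in $\F_Q$. The two polynomials in such a pair have the same set $I$ of roots in $Y$. Fix $I$, and put $i=|I|<K$ and $\Pi=\prod_{x\in I}(X-x)$. Each of $g/\Pi$ and $g'/\Pi$ is a product of $L-i$ distinct linear factors with roots outside $Y$. They have the same class in $\mathcal H=\mathcal H(\Delta/\Pi,j)$, and
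\[
|\mathcal H|\ge Q^{K-1-i}(1-1/Q)^K=(1-o(1))Q^{K-1-i}.
\]

By Theorem~\ref{thm:weil}, $|\sum_{x\notin Y}\chi(X-x)|\le2K\sqrt Q$ for each nontrivial character $\chi$ of $\mathcal H$. By orthogonality, the number of pairs of ordered $(L-i)$-tuples outside $Y$ whose products have the same class is
\[
\frac1{|\mathcal H|}\sum_\chi\Bigl|\sum_{x\notin Y}\chi(X-x)\Bigr|^{2(L-i)}
\le Q^{2(L-i)}\Bigl(\frac1{|\mathcal H|}+\Bigl(\frac{4K^2}Q\Bigr)^{L-i}\Bigr)
\le(1+o(1))Q^{2L-K+1-i}.
\]
Here we used $(4K^2/Q)^{L-i}\le(Q^{-5/6})^{3K/2}\le Q^{-K}$. Each pair $(g,g')$ accounts for $(L-i)!^2\ge L!^2/L^{2i}$ pairs of tuples. Summing over $I$ gives
\[
\Pr(\mathcal E_f\cap\mathcal E_{f'})
\le\frac{1+o(1)}{L!^2}\sum_{I\subseteq Y}\Bigl(\frac{L^2}Q\Bigr)^{|I|}
\le\frac{1+o(1)}{L!^2}\Bigl(1+\frac{L^2}Q\Bigr)^K.
\]
Since $KL^2/Q\to0$, this proves~\eqref{eq:pair}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
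Given a hexagonal instance of size $N$, let $\ell$ be the least power of $p$ that is at least $N^{1/\kappa}$. Take $s=1$, so that $M=1$ and $Q=|\Kfield|=\ell^6$. Then $K=\lfloor Q^\kappa\rfloor$ satisfies $N^6\le K\le\ell^{6\kappa}$. Apply Section~\ref{subsec:construction} with this $K$, with $A=\F_\ell\setminus\{0,1\}$, and with $d=2m$. This gives a word $y$ on a set $\D\subset\Kfield^\times$ of size $O(\ell)$.

Put $L=3K-2m$. Choose $u,v$ as in Lemma~\ref{lem:padding}, conditioned on $v$ having no root in $\Kfield$. The values of an unconditioned $v$ are $3$-wise independent. By the Bonferroni inequalities, the conditioning event has probability at least
\[
\binom Q2Q^{-2}-\binom Q3Q^{-3}\ge\frac14.
\]
We make $N$ attempts to sample such a $v$, and take $v=1$ if all fail. Extend $y$ to $\Kfield$, or to $\Kfield^\times$, by setting $y(x)=u(x)/v(x)$ for $x\notin\D$. This takes time $\poly(Q)=\poly(N)$.

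For every $f$ of degree less than $K$, the polynomial $u-vf$ is monic of degree $L$. So $f$ has at most $L$ agreements outside $\D$. If it has $4K$ agreements in all, then at least $K+2m$ of them lie in $\D$, and $\Gamma$ has a realization by Proposition~\ref{prop:sound}.

Conversely, suppose that $\Gamma$ has a realization. Let $\mathcal F$ be the set of polynomials of degree less than $K$ with $K+2m$ agreements in $\D$. Take $\delta=2m$ in~\eqref{eq:modulus}. Then $\deg h=O(N^2)$, so $A$ is unbiased by Lemma~\ref{lem:unbiased}, and $\deg h\cdot\log\ell=o(K)$. Also $t_j=(\frac12+o(1))K=o(|A|)$. Thus Proposition~\ref{prop:complete} applies. Using $\binom at\ge(a/t)^t$ and $t_1+t_2\ge K$, we obtain
\[
|\mathcal F|\ge(\ell/K)^Ke^{-o(K)},\qquad
\frac{|\mathcal F|}{L!}\ge\Bigl(\frac{\ell}{27K^4}\Bigr)^Ke^{-o(K)}\longrightarrow\infty,
\]
because $24\kappa<1$. Apply Lemma~\ref{lem:padding} with $Z=\Kfield^\times\setminus\D$. The conditioning multiplies its failure probability by at most four. So with probability $1-o(1)$, some $f\in\mathcal F$ has $K+2m+L=4K$ agreements.
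\end{proof}

\section{Prime fields}\label{sec:prime}

Over a prime field we again use witnesses that are polynomials in $X^M$. With no Frobenius available, we exclude unintended solutions by a union bound.

\begin{proof}[Proof of Theorem~\ref{thm:prime}]
We reduce from the NP-complete problem \textsc{Partition}: given positive integers $a_1,\dots,a_N$, decide whether $\sum_i\pm a_i=0$ for some signs. Appending an even number of copies of $1+\sum_i a_i$ does not change the answer. We may therefore assume that $N$ is large and $\sum_ia_i<2^N$.

\emph{Construction.} Let $M$ be the largest power of two with $M\le(2NM)^\alpha$. Put $n=2NM$, $d=\lfloor n^\alpha\rfloor$, and $K=NM-d$. Then $n=\poly(N)$ and $M\le d<2M$. Find a prime $p\equiv1\pmod M$ between $2^{4n}$ and $2^{4n+1}$ by random sampling. Since $M\le\log p$, the Siegel--Walfisz theorem shows that each trial succeeds with probability $\Omega(1/n)$. Let $\mu_M\subseteq\F_p$ be the group of $M$th roots of unity.

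The Fermat curve $x^M-y^M=2a_i$ is absolutely irreducible. By the Hasse--Weil bound, it has at least $p/2$ points over $\F_p$ with nonzero coordinates. Independently for each $i$, choose a uniformly random such point $(\xi_i,\xi_i')$, and write
\[
\xi_i^M=t_i+a_i,\qquad (\xi_i')^M=t_i-a_i,\qquad \tau=\sum_it_i.
\]
To sample the point, draw $t_i$ until both $t_i\pm a_i$ are nonzero $M$th powers, and then take random $M$th roots. There are at least $p/(2M^2)$ admissible values of $t_i$, and $t_i$ is uniform among them. Hence, with probability $1-o(1)$, the sampling ends in polynomial time and the $2N$ cosets $\xi_i\mu_M$, $\xi_i'\mu_M$ are distinct. Otherwise we output a fixed instance.

Let $\Omega$ be the union of these cosets. The evaluation set is $\{1/\eta:\eta\in\Omega\}$, and the word is $y(x)=(\tau x^M-1)/x^{d+1}$. By considering $1-\tau X^M+X^{d+1}f$, we see that some $f$ of degree less than $K$ has $K+d=NM$ agreements if and only if some $NM$-subset $S\subseteq\Omega$ satisfies
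\begin{equation}\label{eq:prime}
\prod_{\eta\in S}(1-\eta X)\equiv1-\tau X^M\pmod{X^{d+1}}.
\end{equation}

\emph{Completeness.} If $\sum_i\eps_ia_i=0$ with $\eps_i=\pm1$, then $\prod_i\bigl(1-(t_i+\eps_ia_i)X^M\bigr)$ is a product of the required form. It is congruent to $1-\tau X^M$ modulo $X^{2M}$, and $d+1\le2M$.

\emph{Soundness.} Since $d\ge M$, Newton's identities and~\eqref{eq:prime} give
\begin{equation}\label{eq:moments}
\sum_{\eta\in S}\eta^j=0\quad(0<j<M),\qquad \sum_{\eta\in S}\eta^M=M\tau.
\end{equation}
Write $S=\bigcup_i(\xi_iS_i\cup\xi_i'S_i')$ with $S_i,S_i'\subseteq\mu_M$, and fix one of the $2^n$ patterns $(S_i,S_i')_i$.

Suppose first that some $S_i$ or $S_i'$ is neither empty nor all of $\mu_M$. By Fourier inversion on $\mu_M$, there is a $j$ with $0<j<M$ for which $c=\sum_{\zeta\in S_i}\zeta^j$ and $c'=\sum_{\zeta\in S_i'}\zeta^j$ are not both zero. Once the other points are fixed, \eqref{eq:moments} prescribes $c\xi_i^j+c'(\xi_i')^j$. By B\'ezout's theorem, at most $M^2$ points of the Fermat curve qualify. So~\eqref{eq:moments} holds with probability at most $2M^2/p$.

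Otherwise, put $e_i=|S_i|/M$ and $e_i'=|S_i'|/M$, which lie in $\{0,1\}$. The last equation in~\eqref{eq:moments} becomes
\[
\sum_i(e_i+e_i'-1)t_i+\sum_i(e_i-e_i')a_i=0.
\]
If some $e_i+e_i'\ne1$, this too has probability at most $2M^2/p$. Thus, except with probability $2^{n+1}M^2/p=o(1)$, every solution has $e_i+e_i'=1$ for all $i$. It then gives $\sum_i\pm a_i\equiv0\pmod p$, and this sum vanishes in $\Z$ because $\sum_ia_i<p$.
\end{proof}

\section{Why the gap stops at \texorpdfstring{$n/\log n$}{n/log n} in large characteristic}\label{sec:sharp}

The algorithm in this section is that of Brakensiek, Chen, Putterman, Zhang, and Zheng~\cite{BCPZZ}, with the monomials used by Harsha, Kumar, and Saptharishi~\cite{HKS}. Quantitative analyses are also given by Dao, Kominers, and Thaler~\cite{DKT}. We claim no new algorithm. We include the count because the main statements of~\cite{BCPZZ,HKS} keep $d/n$ fixed, whereas we need it to tend to zero.

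Write $f^{[j]}$ for the $j$th Hasse derivative. We use Kopparty's solver~\cite{Kop} in the form stated in~\cite{HKS}. Let $0\ne\Phi\in\F_Q[X,Y_0,\dots,Y_r]$, and suppose that the characteristic exceeds $K$ and every $\deg_{Y_j}\Phi$. Then all $f$ of degree less than $K$ with $\Phi(X,f,f^{[1]},\dots,f^{[r]})=0$ can be listed in time $Q^{O(r)}\poly(K,\deg\Phi)$.

\begin{lemma}\label{lem:algorithm}
Let $K,d\ge1$ with $K+d\le n$, and put $r=\lceil250n/K\rceil^{\lceil n/d\rceil}$. If $r^3\le n<\operatorname{char}\F_Q$, then bounded-distance decoding with gap $d$ is solvable in time $Q^{O(r)}$.
\end{lemma}

\begin{proof}
Choose an integer $\mu$ with
\[
0\le\mu-\frac K{K+d}\,r^2(2+\log r)\le r^2,
\]
and put $J=\mu(K+d)/K$. Then $r^2(2+\log r)\le J<r^3$. Let
$\Sigma(z)=\{x\in\mathbb R_{\ge0}^r:\sum_jjx_j\le z\}$, let $\nu$ be the volume of $\Sigma(r^3)$, and write $|x|=\sum_jx_j$. We seek $\Phi$ in the span of the monomials
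\[
X^aY_0^{b_0}Y_1^{b_1}\cdots Y_r^{b_r},\qquad
b=(b_1,\dots,b_r)\in\Sigma(r^3),\qquad a+K(b_0+|b|)<KJ.
\]
For a given $b$ there are at least $\frac K2\max(J-|b|,0)^2$ pairs $(a,b_0)$. The mean of $|x|$ on $\Sigma(r^3)$ is $\frac{r^3}{r+1}\sum_{j\le r}1/j\le r^2(1+\log r)$. Rounding the points of $\Sigma(r^3)$ down and applying Jensen's inequality, we find that the number of monomials is at least
\begin{equation}\label{eq:unknowns}
\frac K2\int_{\Sigma(r^3)}\max(J-|x|,0)^2\,dx\ge\frac12K\nu r^4.
\end{equation}

At each evaluation point $x_0$, require that $\Phi$ become divisible by $Z^\mu$ after the substitution
\[
X=x_0+Z,\qquad Y_0=y(x_0)-\sum_{j=1}^r(-Z)^jY_j+Z^{r+1}U,
\]
where $Z$ and $U$ are new variables. Every resulting monomial has the form $Z^i(Z^{r+1}U)^eY_1^{c_1}\cdots Y_r^{c_r}$ with $i\ge0$ and $c\in\Sigma(r^3+i)$. The unit cubes based at the integer points of $\Sigma(r^3+i)$ lie in $\Sigma(r^3+i+r^2)$, so there are at most $\nu\exp(1+i/r^2)$ such $c$. Only monomials with $(r+1)e<k:=\mu-i$ give conditions. Hence the total number of homogeneous linear conditions is at most
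\[
n\nu\exp(1+\mu/r^2)\sum_{k\ge1}\Bigl(\frac kr+1\Bigr)\exp(-k/r^2)
\le n\nu\exp(4)\,r^{K/(K+d)}(r^3+r^2)
\le110\,n\nu r^{4-d/n}.
\]
Since $r^{d/n}\ge250n/K$, this is less than~\eqref{eq:unknowns}. So a nonzero $\Phi$ exists, and linear algebra finds one in time $\poly(Q)\,r^{O(r)}\le Q^{O(r)}$.

Suppose that $\deg f<K$ and $f(x_0)=y(x_0)$. By Taylor's formula
$f(x_0)=\sum_j(-Z)^jf^{[j]}(x_0+Z)$, the values $Y_j=f^{[j]}(x_0+Z)$ satisfy the substitution for some $U\in\F_Q[Z]$. Thus $\Phi(X,f,\dots,f^{[r]})$ vanishes to order $\mu$ at $x_0$. Its degree is less than $KJ=\mu(K+d)$, so it is zero whenever $f$ has $K+d$ agreements. List all solutions with Kopparty's solver and test each one.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
We may assume $K+d\le n$. The hypotheses give $r=\exp(O(n/d))=n^{o(1)}$, so Lemma~\ref{lem:algorithm} applies for large $n$, with running time $2^{n^{o(1)}}$. Composing it with a polynomial-time reduction from SAT gives the last assertion.
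\end{proof}

\section{Comparison and open problems}\label{sec:open}

\subsection{Comparison with earlier results}

The table lists the NP-hardness results discussed in this paper. Only the last row concerns full-length codes.

\begin{center}
\small
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{@{}lllll@{}}
\toprule
Result & Gap $d$ & Alphabet size & Rate & Reduction\\
\midrule
\cite{GGG} & $\Theta(\log n/\log\log n)$ & $2^{\poly(n)}$ & constant & deterministic\\
\cite{WZ} & $n^\alpha$, $\alpha<1/2$ & $2^{\Theta(n^\eta\log n)}$ & $\to1/2$ & deterministic\\
Theorem~\ref{thm:main}(a) & $n^\alpha$, $\alpha<1$ & $\le n^6$ & any constant & deterministic\\
Theorem~\ref{thm:main}(b),(c) & $\Theta(n/\log n)$ & $\le n^{12}$ & any constant & randomized\\
Theorem~\ref{thm:prime} & $n^\alpha$, $\alpha<1$ & prime, $2^{O(n)}$ & $\to1/2$ & two-sided error\\
Theorem~\ref{thm:full} & $3K$ & $n$ or $n+1$ & $\to0$ & randomized\\
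\bottomrule
\end{tabular}
\end{center}

\subsection{Remaining questions}

\paragraph{Full length at constant rate.}
Proposition~\ref{prop:sound} begins by finding $K$ agreements inside a proper subfield. This step requires $K\le\sqrt Q$, so a full-length code of constant rate would need a different source of soundness. The same step has no analogue over prime fields of polynomial size.

\paragraph{Derandomization.}
The only random choice in Theorem~\ref{thm:main}(b),(c) is the unbiased set $A$. An explicit unbiased set of size $O(\deg h\cdot\log\ell)$ would give deterministic hardness at a gap of order $n/\log n$. To derandomize Theorem~\ref{thm:full}, one would need an explicit replacement for the pair $(u,v)$.

\paragraph{Small characteristic.}
Proposition~\ref{prop:sharp} says nothing about fixed characteristic. There, Hamming balls at a linear gap can contain $n^{\Omega(\log n)}$ codewords~\cite{AGG,Zhu}. We do not know whether decoding remains NP-hard for some gap $d$ with $d\log n/n\to\infty$ in that setting.

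\end{document}
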